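# Homogenization of oscillating contact angle conditions and contact angle hysteresis for mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the level set mean curvature flow in a half space, with a contact angle on the wall determined by a Poisson field of small defects. Two questions are answered. The first is the existence of deterministic numbers $d_-\le d_+$ which separate pinned contact lines from moving ones. They replace the single ergodic constant of a uniformly elliptic boundary problem. The second is homogenization. Almost surely, globally in time and through singularities, the flow converges to mean curvature flow with contact angle hysteresis. In three dimensions $d_-<d_+$ for every non-constant medium in our class.

**Résumé.** Nous étudions le mouvement par courbure moyenne dans un demi-espace dont la paroi porte des défauts poissonniens. Nous construisons deux seuils déterministes d'accrochage, puis nous démontrons l'homogénéisation presque sûre vers une loi d'hystérésis de l'angle de contact. En dimension trois, ces seuils sont distincts.

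## 1. Introduction

Let $n\ge3$, $H=\{x=(x',x_n):x_n>0\}$ and $W=\partial H$. We study the limit as $\varepsilon\to0$ of

$$u_t-\operatorname{tr}_{Du}D^2u-f|Du|=0\qquad\text{in } H\times(0,\infty),\tag{1.1}$$

$$-u_{x_n}-g(x'/\varepsilon)\,|D'u|=0\qquad\text{on } W\times(0,\infty).\tag{1.2}$$

Here $f\in\mathbb R$, $D'$ is the gradient in $x'$, and $\operatorname{tr}_pX$ is the trace of $X$ on the hyperplane $p^\perp$. Each superlevel set of $u$ is a liquid drop driven by mean curvature and the pressure $f$. It meets the wall $W$ at the angle $\theta$ given by $\cot\theta=g(x'/\varepsilon)$.

Let $\Pi$ be a Poisson process of intensity $\rho>0$ on $W$. We assume that
$$g(y)=G(\Pi-y),$$
where $G$ is a bounded, rotation invariant function on the locally finite subsets of $W$ such that, for $0\le\eta\le1$,

$$G(X)\le G(Y)+C_0\eta\quad\text{if every point of } X\cap B_1 \text{ is within distance }\eta\text{ of } Y.\tag{1.3}$$

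Thus $G$ is local and increasing, and $g$ is Lipschitz. A typical case is $g(y)=g_0+\max_{z\in\Pi}\varphi(|y-z|)$, with $\varphi\ge0$ Lipschitz and zero on $[1,\infty)$. Defects that lower $g$ are covered by changing $u$ into $-u$. Neither the defects nor their density need be small.

For a uniformly elliptic operator, Arisawa [3] proved that an oscillating Neumann condition is governed by a unique number $d$, the averaged reflection force, and used $d$ to homogenize it. She also showed by examples that $d$ need not be unique for degenerate operators. Her homogenization theorem excludes these. The following planar example shows what happens for (1.1).

**Example 1.1.** *Let $n=2$ and $f=0$. Every number $d$ in the range of $g$ is the cotangent of the contact angle of a stationary wedge.*

*Proof of Example 1.1.* The free boundary of $\{x_1+dx_2\le z\}$ is straight. It satisfies the angle condition as soon as $g(z/\varepsilon)=d$. ∎

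For $n\ge3$ the contact line is extended and flexible, and it cannot follow the extreme values of $g$. We show that an interval $[d_-,d_+]$ survives, and that the effective condition is

$$\operatorname{median}\big\{u_t,\ -u_{x_n}-d_-|D'u|,\ -u_{x_n}-d_+|D'u|\big\}=0\qquad\text{on } W\times(0,\infty).\tag{1.4}$$

This is the classical law of contact angle hysteresis. The contact line advances only when $\cot\theta=d_-$, recedes only when $\cot\theta=d_+$, and is at rest in between. Put
$$a=\frac{g}{\sqrt{1+g^2}},\qquad \bar a=\mathbb E\,a(0),\qquad \bar d=\frac{\bar a}{\sqrt{1-\bar a^2}}.$$
The number $\bar d$ corresponds to Cassie's averaged angle.

**Theorem 1.2.** *There are deterministic numbers $d_-\le\bar d\le d_+$ such that the following holds almost surely. Let $f\in\mathbb R$, let $u_0\in C(\overline H)$ vanish at infinity, and let $u_\varepsilon$ be any bounded viscosity solutions of (1.1)–(1.2) with initial datum $u_0$. Then $u_\varepsilon$ converges, uniformly on $\overline H\times[0,T]$ for every $T$, to the unique bounded viscosity solution of (1.1), (1.4) that has initial datum $u_0$ and vanishes at spatial infinity.*

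*If $n=3$ and $G$ is not constant, then $d_-<\bar d<d_+$.*

Solutions $u_\varepsilon$, possibly discontinuous, exist by Perron's method. Their uniqueness, known for smooth $g$ from G. Barles [4] and H. Ishii and M.-H. Sato [21], is not needed.

The uniformly elliptic theory of [3] was developed further in [5], [9] and, for random data, in [18]. In all of these the effective datum is single valued.

The explanation of hysteresis by pinning on defects goes back to J.-F. Joanny and P.-G. de Gennes [22]. Global energy minimizers see only an averaged angle [1], [16], [24]. L. Caffarelli and A. Mellet [8] constructed local minimizers with other apparent angles on periodic walls. The pinning interval has been studied for dilute defects in the Bernoulli model [17], and computed numerically by capillary mean curvature flow [23]. Evolutions in which a hysteresis law is postulated are analysed in [2] and [10].

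The closest result to ours is that of W. Feldman and Z. Huang [15]. They derive a rate independent law from a linearized model, the heat equation with a Neumann datum depending periodically on $u$ alone. For random media, pinning at small forces is proved in [13], [14], and criteria for motion are given in [6], [19]. We know of no earlier homogenization theorem for (1.1)–(1.2) with $n\ge3$.

The main difficulty is that the angles at which pinning can be proved and those at which motion can be proved might leave a gap. We close it with M. Talagrand's sharp threshold inequality [25] and a deformation of generalized minimal surfaces, which converts a small change of the Poisson intensity into a small change of angle. The deformation combines Laguerre and Möbius transformations with a version of Caffarelli's thickening by balls of variable radius [7]. The patching of local barriers follows an idea of [13], and the multiscale iteration is of the kind used in [6].

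The plan of the paper is as follows.

§2. Static sets and their deformations.
§3. Existence of the numbers $d_-$ and $d_+$.
§4. The gap between the two numbers.
§5. Homogenization of the oscillating contact angle condition.

Throughout, $\Lambda\ge3$ is such that $|g|\le\Lambda-2$. Unless otherwise stated, $C$ depends only on $n$, $\Lambda$ and $C_0$. The horizontal part of a vector $p$ is $p'$. For a horizontal unit vector $e$ we write
$$\lambda_{c,e}(x)=x\cdot e+cx_n,\qquad \lambda_c=\lambda_{c,e_1}.$$
Note that $\lambda_c$ increases with $c$ on $\overline H$. Viscosity solutions are understood as in [11], [20], with the boundary condition in the relaxed sense.

## 2. Static sets and their deformations

If $u$ is a supersolution for the data $(g,f)$, then $-u$ is a subsolution for $(-g,-f)$. We can therefore treat the liquid and the dry phase together, with wall data $b=g$ and $b=-g$ respectively. In this section $\varepsilon=1$.

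Let $Z\subset\overline H\times\mathbb R$ be closed. A $C^2$ function $\phi$ *touches* $Z$ at $(x_0,t_0)\in Z$ if $D\phi(x_0,t_0)\ne0$ and $\phi$ has a local maximum there relative to $Z\cap\{t\le t_0\}$. We call $Z$ a *$(b,h)$-subflow* in a given region if, at every touching point in that region,

$$-\phi_t+\operatorname{tr}_{D\phi}D^2\phi\le h|D\phi|,\qquad\text{or}\qquad x_0\in W\ \text{ and }\ \phi_{x_n}\le b(x_0)|D'\phi|.\tag{2.1}$$

These are the *interior inequality* and the *wall inequality*. A closed set $A\subset\overline H$ is *$(b,h)$-static* if the same holds without the time variable; compare B. White [26]. With
$$\nu=D\phi/|D\phi|,\qquad K[\phi]=\operatorname{tr}_{\nu}D^2\phi/|D\phi|,$$
the two inequalities then read $K[\phi]\le h$ and $\nu_n\le b|\nu'|$. We use four elementary facts.

**(F1)** If $u$ is a subsolution for $(b,f)$, every set $\{u\ge s\}$ is a $(b,|f|)$-subflow. This is the invariance of geometric equations under monotone changes of $u$ [20].

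**(F2)** Subflows and static sets are stable under local Hausdorff convergence, with $h$ converging and $b$ converging locally uniformly.

**(F3)** At a touching point on $W$ with $D'\phi\neq0$, the wall inequality holds. Indeed, $\phi-\alpha x_n+Mx_n^2$ also touches, and it violates the interior inequality for large $M$. Let $\alpha\downarrow0$.

**(F4)** If $u$ is a subsolution and $u-\phi$ has a local maximum where $D\phi=0$ and $D^2\phi=0$, then $\phi_t\le0$, even on $W$. To see this, make the maximum strict and replace $\phi$ by $\phi-\alpha x_n$. The new maximum point is either in $H$ or is the old point, where the boundary inequality fails. Let $\alpha\downarrow0$.

As in [4], our test functions are built from a gauge. For $|c|\le\Lambda-1$ put
$$\gamma_c(z)=cz_n+S(z),\qquad S(z)=(|z'|^2+\Lambda^2z_n^2)^{1/2}.$$
Then $\gamma_c$ is comparable to $|z|$. Since $0\le S-|z'|\le\Lambda|z_n|$,

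$$\partial_n\gamma_c-c|D'\gamma_c|=\frac{c(S-|z'|)+\Lambda^2z_n}{S}\quad\text{has the sign of } z_n.\tag{2.2}$$

The first lemma says that a strictly static dry set blocks the liquid.

**Lemma 2.1.** *Let $0<h\le1$, and let $u$ be a subsolution for $(g,f)$ with $|f|\le h/2$. Let $A\subset\overline B_\ell\cap\overline H$ be compact and $(-g-h,-h)$-static in $B_\ell$. If $u<0$ on $A\times\{t_1\}$ and on $(A\cap\partial B_\ell)\times[t_1,t_2]$, then $u<0$ on $A\times[t_1,t_2)$.*

*Proof of Lemma 2.1.* Suppose not. For small $\eta>0$, all maximum points of $u-\eta/(t_2-t)$ on $A\times[t_1,t_2)$ lie in $B_\ell\times(t_1,t_2)$. Take a smooth function $c$ with $g+h/3\le c\le g+2h/3$, and maximize
$$u(x,t)-\frac{\eta}{t_2-t}-\Psi(x,y),\qquad \Psi=\beta^{-1}\gamma_{c(y')}(y-x)^4,$$
over $x\in\overline B_{\ell+1}\cap\overline H$, $y\in A$ and $t\in[t_1,t_2)$. As $\beta\to0$ we have $\Psi\to0$ at the maximum, and the maximum points accumulate in $B_\ell\times(t_1,t_2)$. By (F4), $z=y-x\ne0$.

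If $x\in W$, then $z_n\ge0$. By (2.2) and $c>g$, the boundary inequality for $u$ fails strictly. If $y\in W$, then $z_n\le0$, and the function touching $A$ has gradient proportional to $-D\gamma_c+O(|z|)$. By (2.2), the quantity $-\partial_n\gamma_c+(g+h)|D'\gamma_c|$ has a positive lower bound on $\{z_n\le0\}$. So the wall inequality for $A$ fails strictly too.

Put $p=D_x\Psi$ and $q=D_y\Psi$; then $|p+q|\le C|z||p|$, with $C$ now depending on $c$. The theorem of sums [11] gives matrices $X,Y$ such that $\operatorname{diag}(X,Y)$ is at most $D^2\Psi$ up to an arbitrarily small error, and
$$\frac{\eta}{(t_2-t)^2}\le\operatorname{tr}_pX+\frac h2|p|,\qquad h|q|\le\operatorname{tr}_qY.$$
Choose orthonormal bases $\xi_i$ of $p^\perp$ and $\zeta_i$ of $q^\perp$ with $|\xi_i-\zeta_i|\le C|z|$. The form $D^2\Psi$ is at most $C\Psi$ on each pair $(\xi_i,\zeta_i)$. Hence $\eta/(t_2-t_1)^2\le C\Psi\to0$, a contradiction. ∎

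**Lemma 2.2.** *There is $C$ with the following property. Let $|b|<\Lambda$ and $|c|\le\Lambda$. If $A\subset\{\lambda_c\le r\}$ is $(b,0)$-static in $B_{Cr}$ and meets $\overline B_r$, then $A\cap B_{Cr}$ contains a point of height $x_n\ge r$.*

*Proof of Lemma 2.2.* Scale to $r=1$ and write $x=(x_1,\tau,x_n)$. If the claim fails, then $x_n<1$ and $x_1\le\Lambda+1$ on $A\cap B_C$. On $\{|x_1|\le S,\ |\tau|\le S\}$ consider
$$\phi=x_n+\frac\omega S\big(n(x_1+S)^2-|\tau|^2\big).$$
For a small $\omega=\omega(n,\Lambda)$ we have $K[\phi]>0$ and $\phi_{x_n}>\Lambda|D'\phi|$, so $\phi$ cannot touch $A$.

However, $\phi\ge\omega nS-O(1)$ on $A\cap\overline B_1$, while $\phi\le\omega(n-1)S+O(1)$ at points of $A$ with $x_1=-S$ or $|\tau|=S$. For large $S$ and $C=3S$, the maximum of $\phi$ on $A$ is a touching point. ∎

We come to the deformation. For large $L$ set

$$\sigma=1/\log L,\qquad\kappa=\sigma^3,\qquad\delta=\kappa^3,\qquad r=\kappa^{7/2}L,\qquad\ell=L/2.\tag{2.3}$$

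For small $\eta>0$ and either sign, let
$$\Phi(x)=e^{\pm\eta}\,\frac{x+|x|^2q}{1+2q\cdot x+|q|^2|x|^2},\qquad q=-\frac{8\kappa}{L}e_1 .$$
This is a Möbius map preserving $H$ and $W$. On $B_{2L}$ we have $D\Phi=e^{\pm\eta}(I+O(\kappa))$.

**Proposition 2.3.** *Given $C_1$, there is $C$ such that the following holds for small $\eta$ and $L\ge L(\eta)$. Let $b_1,b_2$ be $C_1$-Lipschitz, with $|b_i|\le\Lambda-1$ and $b_1\le b_2\circ\Phi+C_1\eta$ on $W\cap B_L$. Let $|c|\le\Lambda-1$, $|y_0|\le C_1\delta L$ and $(y_0)_n\ge\delta L$. Suppose that a compact set $A\subset\{\lambda_c\le2\delta L\}$ is $(b_1,0)$-static in $B_{L-r}$ and meets $\overline B(y_0,2r)$.*

*Then there is a compact set $A'\subset\overline B_\ell\cap\overline H$ that is $(b_2-\ell^{-4},-\ell^{-4})$-static in $B_\ell$ and satisfies*
$$\overline B(\Phi(y_0),\kappa^4\ell)\subset A'\subset\{\lambda_{c-C\eta}\le\kappa^2\ell-\kappa|x|^2/\ell\}.$$

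*Proof of Proposition 2.3.* We may replace $A$ by $A\cap\overline B_L$. We apply five operations. Each moves points by $O(\eta L)$, so the touching points that matter for $B_\ell$ come from $B_{3L/4}$.

*Step 1. Improving the angle.* Put $\alpha=(6C_1+2)\eta$. For a unit vector $m$ define the linear map
$$T_my=y+y_n\big((\cosh\alpha-1)e_n+\sinh\alpha\,m\big).$$
Let $A_1$ be the union, over $y\in A$, of the closed balls bounded by the spheres $\{T_my:|m|=1\}$. This is the $\alpha$-neighbourhood of $A$ in the hyperbolic metric of $H$.

If $\phi$ touches $A_1$ at $x$ with normal $\nu$, then $x=T_\nu y$ for some $y\in A$, and $\phi\circ T_\nu$ touches $A$ at $y$. Its gradient is a positive multiple of
$$\mu=T_\nu^{\mathsf T}\nu=(\nu',\ \nu_n\cosh\alpha+\sinh\alpha).$$
Expanding the square gives
$$|T_\nu\tau|^2-|\tau|^2=2\sinh\alpha\;\tau_n\,(\mu\cdot\tau).$$
So $T_\nu$ maps $\mu^\perp$ isometrically onto $\nu^\perp$, and $K[\phi]$ and $K[\phi\circ T_\nu]$ have the same sign. Moreover $\mu_n\ge\nu_n+\alpha/2$, and $T_\nu$ fixes $W$ pointwise. Hence $A_1$ is $(b_1-\alpha/2,0)$-static.

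We also have $A_1\subset\{\lambda_{c-C\eta}\le2\delta L\}$. Finally $A_1\supset\overline B(y_0,r)$, because $A_1\supset\overline B(y,\alpha y_n/2)$ for $y\in A$ and $r\ll\alpha\delta L$.

*Step 2. Removing thin layers of the set.* Let
$$Q=\{z:0\le\Lambda z_n\le\eta-|z'|\},\qquad A_2=A_1+Q.$$
If $\phi$ touches $A_2$ at $x=y+z$, then $\phi(\cdot+z)$ touches $A_1$ at $y$, and $z$ maximizes $\nu\cdot z$ on $Q$.

If $z_n=0$, the inequality at $y$ passes to $x$, with a loss $C_1\eta$ in the wall datum. If $z_n>0$, then $\nu_n\ge\Lambda|\nu'|$. The wall inequality then fails at $y$, so the interior inequality holds. Thus $A_2$ is $(b_1-\alpha/2+C_1\eta,0)$-static. In addition, if $\nu_n>\Lambda|\nu'|$, then $z$ is the apex of $Q$ and $x_n\ge\eta/\Lambda$.

*Step 3. Bending.* Let $A_3=\Phi(A_2)$. With $w=e^{\mp\eta}y$, the conformal factor of $\Phi$ at the preimage of $y$ is
$$J(y)=e^{\pm\eta}(1-2q\cdot w+|q|^2|w|^2).$$
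By the conformal law for mean curvature, $K[\phi]$ differs from $J^{-1}K[\phi\circ\Phi]$ by $(n-1)|\nu\cdot D\log J|$ in absolute value. So the interior inequality for $A_3$ takes the form

$$K[\phi](y)\le\frac{C\kappa}{L}\Big(|\nu'|+\frac{y_n}L\Big).\tag{2.4}$$

By Step 2, a touching point with $\nu_n\ge2\Lambda|\nu'|$ has height at least $\eta/2\Lambda$. Together with the argument of (F3), this shows that *every* touching point on $W$ satisfies the wall inequality, with datum $b_2-\alpha/2+2C_1\eta$.

Since
$$\Phi^{-1}(y)=\frac{w-|w|^2q}{1-2q\cdot w+|q|^2|w|^2},$$
we also have $A_3\subset\{\lambda_{c-C\eta}\le C\delta L-7\kappa|y|^2/L\}$.

*Step 4. Restoring the curvature inequality.* Let
$$\varrho(y)=\sigma L\,(y_n/L)^{1+\sigma}\exp\big(\sigma|y'|^2/8L^2\big),\qquad A_4=\bigcup_{y\in A_3}\overline B(y,\varrho(y)).$$
Here $\varrho\le2\sigma y_n$ and $|D\varrho|\le C\sigma$. Since $A_3\subset A_4$ and $A_3\cap W=A_4\cap W$, the wall inequality persists.

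Suppose that $\phi$ touches $A_4$ at $x\in H$, with $D\phi(x)=\nu$. Then $x=y+\varrho(y)\nu$ for some $y\in A_3\cap H$. Put $\mu=\nu+D\varrho(y)$, let $P$ be the orthogonal projection onto $\mu^\perp$, and let $s=|Pe_n|=|\mu'|/|\mu|$. Let $O$ be the rotation in the plane of $\mu$ and $\nu$ that takes $\mu/|\mu|$ to $\nu$. Its angle $\omega$ satisfies $\sin\omega=|PD\varrho|$.

Define a linear map $N$ with values in $\nu^\perp$ by $N\mu=0$ and
$$\varrho(y)N\tau=O\tau-\tau+(\tau\cdot\nu)\nu\qquad(\tau\in\mu^\perp).$$
The map
$$T(\tilde y)=\tilde y+\varrho(\tilde y)\frac{\nu+N(\tilde y-y)}{|\nu+N(\tilde y-y)|}$$
sends $A_3$ into $A_4$ and $y$ to $x$. So $\phi\circ T$ touches $A_3$ at $y$, with gradient $\mu$. For $\tau\in\mu^\perp$,
$$DT\,\tau=O\tau,\qquad\nu\cdot D^2T[\tau,\tau]=D^2\varrho[\tau,\tau]-\varrho|N\tau|^2.$$
Summing over an orthonormal basis of $\mu^\perp$, and using $1-\cos\omega\le\sin^2\omega$, we get

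$$K[\phi](x)\le|\mu|\,K[\phi\circ T](y)-\operatorname{tr}_\mu D^2\varrho+|PD\varrho|^4/\varrho.\tag{2.5}$$

Write $F=\log\varrho$, so that $\operatorname{tr}_\mu D^2\varrho=\varrho(\operatorname{tr}_\mu D^2F+|PDF|^2)$. As $n\ge3$,
$$\operatorname{tr}_\mu D^2F\ge-\frac{(1+\sigma)s^2}{y_n^2}+\frac{\sigma}{4L^2}.$$
By Young's inequality,
$$|PDF|^2\ge\frac{(1+\sigma)^2s^2}{(1+\sigma/2)y_n^2}-\frac{\sigma}{8L^2}.$$
Therefore $\operatorname{tr}_\mu D^2\varrho\ge\frac18\sigma\varrho(s^2y_n^{-2}+L^{-2})$. The last term of (2.5) is at most $C\sigma^2\varrho(s^2y_n^{-2}+L^{-2})$. With (2.4) we arrive at

$$K[\phi](x)\le\frac{C\kappa}L\Big(s+\frac{y_n}L\Big)-\frac{\sigma^2}{16}\Big(\frac{y_n}L\Big)^\sigma\Big(\frac{s^2}{y_n}+\frac{y_n}{L^2}\Big).\tag{2.6}$$

There are three cases.

- If $y_n\ge1/L$, then $(y_n/L)^\sigma\ge e^{-2}$. Since $2s/L\le s^2/y_n+y_n/L^2$ and $\kappa=\sigma^3$, (2.6) gives $K[\phi]\le-\ell^{-4}$.
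- If $y_n<1/L$ and $s\ge1/8\Lambda$, the last term of (2.6) is at most $-\sigma^2L/C$. The conclusion is the same.
- If $y_n<1/L$ and $s<1/8\Lambda$, Step 3 forces $\mu_n<0$. Then $x_n\le2/L$ and $-\nu_n>\Lambda|\nu'|$. We call such touchings exceptional.

*Step 5. Removing the exceptional touchings.* Let $A_5=\{y-z:y\in A_4,\ z\in Q\}\cap\overline H$, and let $\phi$ touch $A_5$ at $x=y-z$.

If $x\in H$, then $\phi(\cdot-z)$ touches $A_4$ at $y\in H$, and $z$ maximizes $-\nu\cdot z$ on $Q$. If this touching were exceptional, $z$ would be the apex, and $y_n\ge\eta/\Lambda>2/L$. This is impossible, so $K[\phi]\le-\ell^{-4}$.

If $x\in W$ and $z_n=0$, the wall inequality passes from $y$ to $x$ with a loss $C_1\eta$. If $x\in W$ and $z_n>0$, one can move from $x$ inside $A_5$ in every direction $v+|v|e_n/\Lambda$ with $v$ horizontal. Hence $\nu_n\le-\Lambda|\nu'|$.

The final wall datum is $b_2-\alpha/2+3C_1\eta=b_2-\eta$. Steps 4 and 5 displace a point $y$ by at most $2\sigma y_n+C\eta$. In the inclusion of Step 3 this costs $C\sigma$ in the slope and a part of the quadratic term. As $C\delta L\le\kappa^2\ell$, the set $A'=A_5\cap\overline B_\ell$ has the required properties. ∎

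## 3. Existence of the numbers $d_-$ and $d_+$

Let $b=\pm g$. We use three events, in which all sets are compact subsets of $\overline B_L\cap\overline H$ or of its product with $[-T,0]$.

- $\mathcal S(c,L)$: with $\delta=(\log L)^{-9}$, some set $A\subset\{\lambda_c\le\delta L\}$ is $(b,0)$-static in $B_L$ and meets $\overline B_{\delta L}$.
- $\mathcal D(c,L,\delta,T)$: some set $Z\subset\{\lambda_c\le\delta L\}$ is a $(b,1/T)$-subflow in $B_L\times(-T,0]$ and meets $\overline B_{\delta L}\times\{0\}$.
- $\mathcal P(c,L,\kappa,y)$, for $y\in\overline H$ with $|y|\le\kappa^2L$: some set $A$ is $(b-L^{-4},-L^{-4})$-static in $B_L$ and
$$\overline H\cap\overline B(y,\kappa^4L)\subset A\subset\{\lambda_c\le\kappa^2L-\kappa|x|^2/L\}.$$

By (F2) these are closed conditions on $b$, so they are measurable. They depend only on $\Pi\cap B_{L+1}$, and they decrease as $c$ increases. A *copy* of an event is its image under a rotation and a translation of the wall. It has a position and a direction, and the same probability as the original.

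Put $\pi_L=\exp(-\sqrt{\log L})$, and define
$$R(b)=\sup\{c\le\Lambda-2:\ \mathbb P(\mathcal S(c,L))\ge\pi_L\ \text{ for arbitrarily large }L\},$$
$$d_+=R(g),\qquad d_-=-R(-g).$$
The wedge $\{\lambda_{2-\Lambda}\le0\}$ is static, so $|R(b)|\le\Lambda-2$.

**Theorem 3.1.** *Let $|c|\le\Lambda-2$ and $c\neq R(b)$. There are scales $L_k\uparrow\infty$, with $L_{k+1}\le L_k^2$, for which the following probability tends to zero faster than every power of $L_k$.*

*(i) If $c>R(b)$: the probability of $\mathcal D(c,L_k,\delta_k,T_k)$, for some $\delta_k\ge1/L_k$ and $T_k\le L_k^4$.*

*(ii) If $c<R(b)$: the probability that $\mathcal P(c,L_k,\kappa_k,-\frac12\kappa_k^2L_ke_1)$ fails, for some $\kappa_k\to0$ with $\kappa_k^4L_k\ge1$.*

Both parts rest on the same iteration. Suppose that

$$s_{k+1}=s_k^{3/2},\qquad L_{k+1}=L_ks_k^{-m},\qquad p_{k+1}\le(s_k^{-M}p_k)^2,\qquad p_0\le s_0^{5M},\tag{3.1}$$

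with $s_0<1$. Induction gives $L_k=L_0(s_0/s_k)^{2m}$ and $p_k\le s_k^{4M+(4/3)^kM}$. So $p_k$ decays faster than every power of $L_k$, and $L_{k+1}\le L_k^2$ for large $k$.

*Proof of Theorem 3.1 (i).*

*Step 1. The first scale.* We claim that $\bigcap_T\mathcal D(c,L,\delta,T)\subset\mathcal S(c,L)$ when $\delta=(\log L)^{-9}$. A limit of the sets $Z$ as $T\to\infty$ is a $(b,0)$-subflow on $(-\infty,0]$. The closure of its projection on $\overline H$ is static. Indeed, if $\phi$ touches this closure strictly, maximize $\phi(x)+\alpha t$ on the subflow and let $\alpha\downarrow0$.

Fix $c_0\in(R(b),c)$. For every large $L_0$ we can thus find $T_0\ge L_0^2$ such that
$$\mathbb P(\mathcal D(c_0,L_0,\delta_0,T_0))\le\pi_{L_0},\qquad\delta_0=(\log L_0)^{-9}.$$
Observe that $\pi_{L_0}$ is smaller than any fixed power of $\delta_0$.

*Step 2. A barrier for one bad region.* Given $z\in W$ and $r>0$, let $\langle x\rangle=(r^2+|x-z|^2)^{1/2}$ and
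$$\psi(x)=8\Lambda\,(x_n+C_2\beta\langle x\rangle)\,(r/\langle x\rangle)^\beta,\qquad 0<\beta\le\tfrac12 .$$
The trace of $D^2\langle x\rangle^{1-\beta}$ on any hyperplane is at least
$$(1-\beta)(n-2-\beta)\langle x\rangle^{-1-\beta}\ge\tfrac14\langle x\rangle^{-1-\beta}.$$
On the other hand $|D^2(x_n\langle x\rangle^{-\beta})|\le C\beta\langle x\rangle^{-1-\beta}$. For a suitable $C_2=C_2(n)$, therefore, $D^2\psi$ has nonnegative trace on every hyperplane.

Moreover $|D\psi|\le C$, $|D^2\psi|\le C/r$ and $|D'\psi|\le C\beta(r/\langle x\rangle)^\beta$. On $W$ we have $\psi_{x_n}=8\Lambda(r/\langle x\rangle)^\beta$. We fix $\beta$ so small that $|D'\psi|\le\frac14(r/\langle x\rangle)^\beta$.

*Step 3. Passing to the next scale.* Let $\ell\ge1$, $T\ge\ell^2$, $|c|\le\Lambda-1$, and let $\delta$ be small. With $m=2+2/\beta$ put
$$L=\ell\delta^{-m},\quad T'=T\delta^{-3m},\quad\delta'=\delta^{3/2},\quad c'=c+3\Lambda\delta,\quad r=\ell\delta^{-2}.$$
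Let $Z$ realize $\mathcal D(c',L,\delta',T')$, and let $z\in W\cap B_L$. Then $0\le\psi\le C\delta^2L$ on $B_L\cap\overline H$. For a large constant $M_1=M_1(n,\Lambda)$, maximize over $Z$ the function
$$\phi=\lambda_{c'}(x)-\delta\Big(x_n-\frac{x_n^2}L+\frac{|x|^2}{M_1L}\Big)+\frac{Lt}{T'}+\psi(x).$$
Comparison with the point of $Z$ in $\overline B_{\delta'L}\times\{0\}$ shows that a maximum point $(\bar x,\bar t)$ has $|\bar x|<L/2$ and $\bar t>-T'/2$.

We have $\frac12\le|D'\phi|\le\frac32$ and $|D\phi|\le C$, with a bound independent of $M_1$. For large $M_1$ this gives $\operatorname{tr}_{D\phi}D^2\phi\ge\delta/CL$. Since $T'\ge L^2\delta^{-2}$, the interior inequality fails. Hence $\bar x\in W$ and the wall inequality holds at $\bar x$.

On $W\cap\overline B(z,r)$ we have $\phi_{x_n}\ge3\Lambda-1>b|D'\phi|$. Consequently $|\bar x-z|>r$.

The choice of $c'$ and $\beta$ gives $\phi_{x_n}\ge c|D'\phi|$ everywhere on $W\cap B_L$. Let $e$ be the direction of $D'\phi(\bar x)$. Taylor's formula yields

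$$\lambda_{c,e}(x-\bar x)\le C\ell^2/r+2LT/T'\le\delta\ell/2\quad\text{on } Z\cap\big(\overline B_{2\ell}(\bar x)\times[\bar t-T,\bar t]\big).\tag{3.2}$$

By (3.2), every copy of $\mathcal D(c,\ell,\delta,T)$ occurs whose position is within $\delta\ell/4$ of $\bar x$ and whose direction is within $\delta/4$ of $e$. We take positions and directions from fixed nets of these meshes. This leaves at most $\delta^{-M}$ copies, with $M=M(n,\Lambda)$.

Apply the argument first with $z=0$, and then with $z$ equal to the point $\bar x$ just found. We obtain two copies at distance at least $r-\ell\ge5\ell$. Such copies are independent, so
$$\mathbb P(\mathcal D(c',L,\delta',T'))\le\big(\delta^{-M}\,\mathbb P(\mathcal D(c,\ell,\delta,T))\big)^2.$$

Starting from Step 1, we obtain (3.1) with $s_k=\delta_k$ and $T_k=T_0(L_k/L_0)^3$. The total increase of slope is $3\Lambda\sum\delta_k$, which is less than $c-c_0$ if $L_0$ is large. Discarding finitely many scales proves (i). ∎

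For part (ii) we need the following result. Let $\mathbb P_p$ be the Bernoulli product measure on $\{0,1\}^N$, and let $I_i(E)$ be the probability that the $i$-th coordinate is pivotal for $E$.

**Lemma A** (Russo's formula and [25, Corollary 1.2]). *For $0<p_0<p_1<1$ there is $C$, independent of $N$, such that for every increasing event $E$ and every $p\in[p_0,p_1]$,*
$$\frac{d}{dp}\mathbb P_p(E)=\sum_iI_i(E)\ge\frac1C\,\mathbb P_p(E)\big(1-\mathbb P_p(E)\big)\log\frac1{\max_iI_i(E)}.$$

**Lemma 3.2.** *Let $|c|\le\Lambda-2$, let $\eta$ be small, and use the notation (2.3). There is $\vartheta>0$ such that, if $L$ is large and $\mathbb P(\mathcal S(c,L))\ge\pi_L$, then for some deterministic $y$,*
$$\mathbb P(\mathcal P(c-C\eta,\ell,\kappa,y))\ge1-L^{-\vartheta}.$$

*Proof of Lemma 3.2.* Below, the upper sign refers to $b=g$ and the lower sign to $b=-g$.

*Step 1. Discretization.* By Lemma 2.2, the set in $\mathcal S(c,L)$ has a point with $x_n\ge\delta L$ and $|x|\le C\delta L$. This region is covered by $C\kappa^{-n/2}$ balls of radius $r$ centred in it. For one of them, $\overline B(y_0,r)$, the set can be chosen to meet it with probability at least $\pi_L^2$.

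Divide $W$ into cubes of side $\eta$. Let $\xi_i=1$ if the $i$-th cube is occupied (upper sign) or empty (lower sign), and $\xi_i=0$ otherwise. Let $b_\xi$ be the medium generated by the centres of the occupied cubes. By (1.3), it is increasing in $\xi$ and $|b_\xi-b|\le C\eta$. The intensities $\rho$ and $\rho e^{\pm\eta}$ correspond to Bernoulli parameters $p_0<p_1$.

For $0\le t\le r$, let $E_t$ be the event that some compact set contained in $\{\lambda_c\le\delta L+t\}$ is $(b_\xi+C\eta,0)$-static in $B_{L-t}$ and meets $\overline B(y_0,r+t)$. This event is increasing in $\xi$ and in $t$, and $\mathbb P_{p_0}(E_0)\ge\pi_L^2$. The translate of $E_t$ by a lattice vector $z$ lies between $E_{t-|z|}$ and $E_{t+|z|}$.

*Step 2. Sharp threshold.* In this step constants may depend on $\eta$ and $\rho$. Put
$$J=\lfloor L^{1/4}\rfloor,\quad t_j=jL^{1/2},\quad q_j=p_0+\frac jJ(p_1-p_0),\quad m_j=\mathbb P_{q_j}(E_{t_j}).$$
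The sequence $m_j$ increases. So $m_{j+1}-m_{j-1}\le8/J$ for at least $J/2$ indices $j$. Fix such a $j$, and let $p\in[q_j,q_{j+1}]$.

The symmetric difference of $E_{t_j}$ and any of its lattice translates by $|z|\le L^{1/2}$ has probability at most $8/J$. Since $p$ stays away from $0$ and $1$, the influences on $E_{t_j}$ of two cubes at distance at most $L^{1/2}$ differ by at most $C/J$.

If some influence exceeds $L^{-1/8}$, it follows that $\sum I_i\ge\frac12L^{3/8}$. Otherwise Lemma A applies with $\max I_i\le L^{-1/8}$. In both cases, with $P=\mathbb P_p(E_{t_j})$,
$$\frac d{dp}\log\frac{P}{1-P}\ge\frac{\log L}C .$$
Summing over these indices,
$$\log\frac{m_J}{1-m_J}\ge\frac{\log L}{C}-2\sqrt{\log L}.$$
As $t_J\le r$, we obtain $\mathbb P_{p_1}(E_r)\ge1-L^{-\vartheta}$.

*Step 3. Return to the original intensity.* Let $\Pi'$ have intensity $\rho e^{\pm\eta}$, and let $b'$ be its medium. On $W\cap B_{3L/2}$, the image of $\Pi'\cap B_{2L}$ under $\Phi$ is a Poisson process of intensity
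$$\rho\, e^{\mp(n-2)\eta}(1+O(\kappa)).$$
By adding points (upper sign) or deleting points (lower sign), we turn it into a process $\Pi$ of intensity $\rho$. By (1.3), the medium $b$ of $\Pi$ satisfies $b'\le b\circ\Phi+C\eta$ on $W\cap B_L$. On the event $E_r$ for $\Pi'$, apply Proposition 2.3 with $b_1=b'+C\eta$ and $b_2=b$. The lemma follows, with $y=\Phi(y_0)$. ∎

**Lemma 3.3.** *Let $\ell\ge1$, $|c|\le\Lambda-1$, and let $\kappa$ be small. Put $\kappa'=\kappa^{3/2}$ and $L=\ell\kappa^{-6}$. If $\mathcal P(c,\ell,\kappa,y)$ fails with probability $p$, then $\mathcal P(c-C\kappa',L,\kappa',-\frac12\kappa'^2Le_1)$ fails with probability at most $(\kappa^{-M}p)^2$, where $M=M(n)$.*

*Proof of Lemma 3.3.* For a large constant $M_1=M_1(n,\Lambda)$ and $j=0,1$, put
$$\chi_j=\lambda_c+\frac{\kappa'}L(|x|^2-M_1x_n^2)+jM_1\ell,$$
$$D_j=\{x\in\overline H:\chi_j+3\Lambda(y_n-x_n)_+\le0\},\qquad\Gamma_j=\{\chi_j=0,\ x_n=y_n\}\cap\overline B_L .$$
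The two smooth faces of $D_j$ have $K\le-\kappa'/L\le-L^{-4}$. If $y_n>0$, the lower face satisfies $\nu_n\le-\Lambda|\nu'|$. If $y_n=0$, the contact line is $\Gamma_j$. In either case $D_j$ is $(b-L^{-4},-L^{-4})$-static in $B_L\setminus\Gamma_j$.

Choose a $\kappa^4\ell$-net of $\Gamma_j$, with at most $\kappa^{-M}$ points. For each net point $q$, consider the translate of $\mathcal P(c,\ell,\kappa,y)$ by $z=q-y\in W$. The families for $j=0$ and $j=1$ are at distance at least $5\ell$, so they are independent. Except with probability $(\kappa^{-M}p)^2$, all events of one family occur. Fix that $j$, and let $A_z$ be the corresponding sets.

The sets $A_z\cap B_\ell(z)$ cover $\Gamma_j$. Since $|D\chi_j-D\lambda_c|\le C\kappa'$ on $B_{2L}$, and $|y|\le\kappa^2\ell$,
$$\chi_j(x)\le C\kappa'\ell-\kappa|x-z|^2/\ell\qquad\text{on }A_z.$$
In particular $A_z\cap\partial B_\ell(z)\subset D_j$.

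Let $A=(D_j\cup\bigcup_zA_z)\cap\overline B_L$. Each point of $A\cap B_L$ belongs either to $D_j\setminus\Gamma_j$ or to some $A_z\cap B_\ell(z)$. A function touching $A$ at that point also touches the member containing it. Hence $A$ is $(b-L^{-4},-L^{-4})$-static in $B_L$.

Finally, $\chi_0\le\ell\le\kappa'^2L$ on $A$, and $\chi_0\ge\lambda_{c-M_1\kappa'}+\kappa'|x|^2/L$ on $\overline B_L\cap\overline H$. This gives the upper inclusion. The lower inclusion holds for $D_j$, because $\kappa'^2L=\ell\kappa^{-3}$ and $\kappa'^4L=\ell$. ∎

*Proof of Theorem 3.1 (ii).* Choose $c_0>c$ such that $\mathbb P(\mathcal S(c_0,L))\ge\pi_L$ for arbitrarily large $L$. Take $\eta$ small compared with $c_0-c$, and then such an $L$ large. Lemma 3.2 starts the iteration, since $L^{-\vartheta}$ is smaller than any fixed power of $\kappa$. Lemma 3.3 gives (3.1) with $s_k=\kappa_k$ and $m=6$. The total loss of slope is $C\eta+C\sum\kappa_k<c_0-c$. ∎

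By the Borel–Cantelli lemma, the following holds almost surely, for both signs of $b$, for every rational $c$ covered by Theorem 3.1, and for all large $k$.

> **(∗)** Take positions in a fixed $L_k^{-1}$-net of $W\cap B_{L_k^{30}}$, and directions in a fixed $L_k^{-2}$-net. If $c>R(b)$, none of these copies of the event $\mathcal D$ in (i) occurs. If $c<R(b)$, all of these copies of the event $\mathcal P$ in (ii) occur.

From now on we work on this event. Given $c$ and a small $\varepsilon$, we always choose $k$ by $L_k\le\varepsilon^{-1/10}<L_{k+1}$. After rescaling by $1/\varepsilon$, any fixed bounded part of the wall is then covered by (∗).

**Corollary 3.4.** *Let $x_0\in W$, and let $\phi\in C^2$ satisfy $D'\phi(x_0,t_0)\ne0$. For a sequence $\varepsilon\to0$, let $Z^\varepsilon$ be $(b(\cdot/\varepsilon),h)$-subflows in a fixed neighbourhood of $(x_0,t_0)$, with $h$ fixed. Suppose that the maximum of $\phi$ on $Z^\varepsilon$ in this neighbourhood is attained at $(x_\varepsilon,t_\varepsilon)\to(x_0,t_0)$, with $x_\varepsilon\in W$. Then*
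$$\phi_{x_n}\le R(b)|D'\phi|\qquad\text{at }(x_0,t_0).$$

*Proof of Corollary 3.4.* Otherwise choose a rational $c$ with $R(b)<c<\phi_{x_n}/|D'\phi|$. By (F3), $c<\Lambda-2$. In the variables $X=(x-x_\varepsilon)/\varepsilon$ and $s=(t-t_\varepsilon)/\varepsilon^2$, the forcing is $\varepsilon h\le1/T_k$. For some direction $e$, Taylor's formula gives
$$\lambda_{c,e}(X)\le C\varepsilon L_k^4\le\delta_kL_k/2$$
on the part of $Z^\varepsilon$ where $|X|\le2L_k$ and $-T_k\le s\le0$. As after (3.2), a copy of $\mathcal D(c,L_k,\delta_k,T_k)$ on the net occurs. This contradicts (∗). ∎

## 4. The gap between the two numbers

**Theorem 4.1.** *We have $d_-\le\bar d\le d_+$. If $n=3$ and $G$ is not constant, both inequalities are strict.*

We produce static sets by minimizing an energy. For a set $E\subset H$ of locally finite perimeter, let $\mathcal T(E)\subset W$ be its trace. The capillary energy is
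$$J(E)=\operatorname{Per}(E;H)-\int_{\mathcal T(E)}a,$$
restricted to the region under consideration. Let $\mathcal T_h(E)$ be the trace at height $h$, projected on $W$. In any vertical cylinder,

$$|\mathcal T(E)\,\triangle\,\mathcal T_h(E)|\le\operatorname{Per}(E;\{0<x_n\le h\}).\tag{4.1}$$

Since $\sup|a|<1$, this inequality makes $J$ lower semicontinuous. We quote the density estimate for the wetted region.

**Lemma B** (G. De Philippis and F. Maggi [12, §2]). *Let $a$ be Lipschitz with $\sup|a|<1$, and let $E$ minimize $J$ under compactly supported perturbations in $B_4$. If $|\mathcal T(E)\cap B_2|>0$, then $|\mathcal T(E)\cap B_3|$ is at least a positive constant that depends only on $n$, $\sup|a|$ and the Lipschitz constant of $a$.*

This is their estimate for the integrand $|\nu|-a(x')\nu_n$.

Suppose now that $n=3$ and $G$ is not constant. By (1.3), there is $\beta>0$ such that $g(0)\ge G(\emptyset)+\beta$ with positive probability. Call $z\in W$ *isolated* if $g(z)\ge G(\emptyset)+\beta$ and $\Pi$ has no point in $B_{S+1}(z)\setminus B_1(z)$. For every $S$ this has positive probability.

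Near an isolated point, $a=a_0+w_z$ on $B_S(z)$, where $a_0$ is a constant and $w_z\ge0$ vanishes outside $B_2(z)$. Also $\int w_z\ge v_0$, with $v_0>0$ independent of $S$. Put $F_z(\mathcal T)=\int_{\mathcal T}w_z$.

The next lemma says that the contact line jumps when it reaches an isolated defect. Its proof is a logarithmic cutoff argument of Mermin–Wagner type. It expresses the logarithmically weak stiffness of the contact line found in [22].

**Lemma 4.2.** *There are $S$, $\alpha_0>0$ and $v\in(0,v_0/2)$ with the following property. If $z$ is isolated, and no compactly supported perturbation in $B_S(z)$ lowers $J(E)$ by more than $\alpha_0$, then $F_z(\mathcal T(E))\notin[v,2v]$.*

*Proof of Lemma 4.2.* Let $z=0$, and write $F(E)$ for $F_0(\mathcal T(E))$. First let $E$ be an exact minimizer with $F(E)>0$. By Lemma B, the average of $F(E+y)$ over horizontal $y$ with $|y|\le5$ is at least a fixed fraction of $v_0$. Call this lower bound $6v$; it does not depend on $S$. Choose such a $y$ with $F(E+y)\ge6v$.

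Let $\zeta=1$ on $B_{20}$ and $\zeta=0$ outside $B_{S/2}$, with $|D\zeta|\le C/(|x|\log S)$. Let $E^\pm$ be the image of $E$ under $x\mapsto x\pm\zeta(x)y$. Minimality gives $\operatorname{Per}(E;B_s\cap H)\le Cs^2$. The first order terms cancel in the area formula, so
$$\operatorname{Per}(E^+)+\operatorname{Per}(E^-)-2\operatorname{Per}(E)\le C\int_{\partial^*E\cap H}|D\zeta|^2\le\frac C{\log S}.$$
The Jacobians on $W$ are $1\pm y\cdot D\zeta$, so the terms with $a_0$ cancel exactly. Also $F(E^\pm)=F(E\pm y)\ge0$. Therefore
$$0\le J(E^+)+J(E^-)-2J(E)\le\frac C{\log S}-6v+2F(E).$$
For large $S$ this gives $F(E)>2v$.

Fix this $S$, and suppose that no $\alpha_0$ works. Take counterexamples $E_j$, $w_j$ whose deficits tend to zero. Along a subsequence, $w_j\to w$ uniformly and $E_j\to E$ in $L^1_{\rm loc}$. The usual cut and paste argument on spheres shows that $E$ is a minimizer and that the energies converge on almost every ball. The energies with $a_0+(1\pm t)w$ in place of $a$ are also lower semicontinuous for small $t>0$. Hence the values of $F$ converge as well. So $F(E)\in[v,2v]$, contrary to the first part. ∎

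*Proof of Theorem 4.1.*

*Step 1. A tilted energy.* For $\mathcal T\subset W\cap B_2$ put
$$\mathcal W_\varepsilon(\mathcal T)=\int_{\mathcal T}a(y/\varepsilon)\,dy+\alpha\varepsilon^2\sum_z\chi\big(F_z(\mathcal T/\varepsilon)\big).$$
In the general case we take $\alpha=0$, and the sum is absent. If $n=3$ and $G$ is not constant, we allow small $\alpha$ of either sign. The sum then runs over the isolated points of $3S\mathbb Z^2$, and $\chi$ is $0$ on $[0,v]$, $1$ on $[2v,\infty)$ and linear in between. Let $\pi_0>0$ be the density of these points, and put $a_\alpha=\bar a+\alpha\pi_0$.

For small $|\alpha|$ there is $a^*<1$ such that

$$|\mathcal W_\varepsilon(\mathcal T)-\mathcal W_\varepsilon(\mathcal T')|\le a^*|\mathcal T\triangle\mathcal T'|,\qquad \mathcal W_\varepsilon(\mathcal T)\to a_\alpha|\mathcal T|.\tag{4.2}$$

The limit holds almost surely for finite unions of rational cubes, by the ergodic theorem. The first estimate extends it to all measurable $\mathcal T$.

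*Step 2. Minimizers approach a wedge.* Let $c=a_\alpha/\sqrt{1-a_\alpha^2}$ and $V=\{\lambda_c<0\}\cap H$. In the cylinder $(W\cap B_2)\times(0,2)$, minimize
$$J_\varepsilon(E)=\operatorname{Per}(E)-\mathcal W_\varepsilon(\mathcal T(E))$$
among sets that coincide with $V$ outside $B_1$. By (4.1) and (4.2),
$$J_\varepsilon(E)\ge\operatorname{Per}(E;\{x_n>h\})-\mathcal W_\varepsilon(\mathcal T_h(E)).$$
Along a subsequence of any $L^1$-convergent sequence, the traces $\mathcal T_h$ converge for almost every $h$. Letting $h\downarrow0$ afterwards, we obtain two conclusions. First, $J_\varepsilon$ is lower semicontinuous, so a minimizer $E_\varepsilon$ exists. Second, every limit $E$ of the sets $E_\varepsilon$ satisfies $\bar J(E)\le\bar J(V)$, where $\bar J=\operatorname{Per}-a_\alpha|\mathcal T|$.

If $\bar\nu$ is the outer normal of the face of $V$, the divergence theorem gives
$$\bar J(E)-\bar J(V)=\int_{\partial^*E\cap H}(1-\nu_E\cdot\bar\nu).$$
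Hence $E=V$.

Let $A_\varepsilon$ be the support of $E_\varepsilon$. For $x\in A_\varepsilon\cap\overline B_{1/2}$ and $s<1/2$, put $m(s)=|E_\varepsilon\cap B_s(x)|$. Compare $E_\varepsilon$ with $E_\varepsilon\setminus B_s(x)$, and use (4.1) and (4.2). This gives, for almost every $s$,
$$(1-a^*)\operatorname{Per}(E_\varepsilon\cap B_s(x);H)\le2m'(s).$$
The isoperimetric inequality yields $m(s)\ge s^n/C$. Thus all limit points of $A_\varepsilon\cap\overline B_{1/2}$ lie in $\overline V$, and $\operatorname{dist}(0,A_\varepsilon)\to0$.

*Step 3. Minimizers are static.* By Lemma 4.2, if $|\alpha|\le\alpha_0$, perturbations of $E_\varepsilon$ in sufficiently small balls of $B_{3/4}$ do not change the sum in $\mathcal W_\varepsilon$. So in such balls $E_\varepsilon$ minimizes the capillary energy with coefficient $a(\cdot/\varepsilon)$.

Suppose that $\phi$ touches $A_\varepsilon$ strictly at $x\in B_{3/4}$, with $\phi(x)=0$, and violates both alternatives in (2.1) for the data $(g(\cdot/\varepsilon),0)$. Near $x$, the field $N=D\phi/|D\phi|$ has $\operatorname{div}N>0$, and $N_n>a(\cdot/\varepsilon)$ on $W$. For small $s>0$, the part $E'$ of $E_\varepsilon\cap\{\phi>-s\}$ near $x$ has positive measure and small diameter. The divergence theorem on $E'$ gives, for almost every such $s$,
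$$0<\int_{E'}\operatorname{div}N\le J_\varepsilon(E_\varepsilon)-J_\varepsilon(E_\varepsilon\setminus E').$$
This is impossible. Hence $A_\varepsilon$ is $(g(\cdot/\varepsilon),0)$-static in $B_{3/4}$.

*Step 4. Conclusion.* For small $\mu>0$ and large $M_1$, the function
$$\phi=\lambda_c-\mu(x_n-x_n^2+|x|^2/M_1)$$
has $K[\phi]>0$. It attains its maximum on $\overline V\cap\overline B_{1/2}$ only at $0$. So its maximum points on $A_\varepsilon\cap\overline B_{1/2}$ tend to $0$, and they lie on $W$. Corollary 3.4 gives $c-\mu\le R(g)$, whence $c\le d_+$.

The same arguments for $H\setminus E_\varepsilon$ give $-c\le R(-g)$, that is, $d_-\le c$. The choice $\alpha=0$ proves the first assertion. Small $\alpha$ of both signs prove the second. ∎

## 5. Homogenization of the oscillating contact angle condition

We first need a comparison principle for the limit problem. For completeness we give a proof, which adapts the doubling of variables in [4].

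**Lemma 5.1.** *Let $u$ be a bounded subsolution and $v$ a bounded supersolution of (1.1), (1.4) on $\overline H\times[0,T]$. Suppose that both tend to zero as $|x|\to\infty$, uniformly in $t$. If $u\le v$ at $t=0$, then $u\le v$ for $t<T$.*

*Proof of Lemma 5.1.* Suppose not. Choose $\eta>0$ so that $u-v-2\eta/(T-t)$ has a positive maximum. For $\sigma>0$, let $d(\tau)\in[d_-,d_+]$ be smooth, equal to $d_+$ for $\tau\le-\sigma$ and to $d_-$ for $\tau\ge\sigma$. Put
$$\Psi(z,\tau)=\beta^{-1}\gamma_{-d(\tau)}(z)^4,\qquad\Theta(z,\tau)=\Psi(z,\tau)+\sigma^{-4}(|\tau|-\sigma)_+^3,$$
and maximize
$$u(x,t)-v(y,s)-\frac\eta{T-t}-\frac\eta{T-s}-\Theta(x-y,t-s)+\alpha(\tanh x_n+\tanh y_n).$$
We choose $\sigma$, then $\beta$, then $\alpha$ small. The maximum is attained in a fixed compact set, with $t,s>0$. For fixed $\sigma$, the value of $\Psi$ at the maximum tends to zero as $\alpha\to0$ and then $\beta\to0$. Since $|\Psi_\tau|\le C_\sigma\Psi$, we may assume that $|\Psi_\tau|<\eta/T^2$. Write $\tau=t-s$.

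Suppose that $x\in W$. By (2.2), the test function $\phi$ for $u$ satisfies $-\phi_{x_n}\ge d(\tau)|D'\phi|+\alpha$. If $\tau>-\sigma$, then $\phi_t>0$, so the first two entries in (1.4) are positive. If $\tau\le-\sigma$, the last two entries are positive. In both cases the boundary inequality for $u$ fails strictly.

Suppose that $y\in W$. The test function for $v$ satisfies $-\phi_{y_n}\le d(\tau)|D'\phi|-\alpha$, and $\phi_s<0$ if $\tau<\sigma$. Again two entries in (1.4) have the wrong sign.

So both interior inequalities hold. Put $\mathcal F(p,X)=\operatorname{tr}_pX+f|p|$. The theorem of sums gives
$$2\eta/T^2\le\mathcal F^*(p_1,X)-\mathcal F_*(p_2,Y),\qquad p_1,p_2=D_z\Theta+O(\alpha),$$
where $X$ and $Y$ are bounded and $X\le Y+O(\alpha)$. Let $\alpha\to0$ along a subsequence. If $x-y$ tends to a nonzero vector, the right side has upper limit at most $0$, by continuity and ellipticity. If $x-y\to0$, then $p_1,p_2\to0$, $X\le o(1)$ and $Y\ge-o(1)$, with the same conclusion. This is a contradiction. ∎

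Let $\overline u$ and $\underline u$ be the upper and lower half relaxed limits of $u_\varepsilon$.

**Lemma 5.2.** *We have $|u_\varepsilon|\le\sup|u_0|$ and $\overline u=\underline u=u_0$ at $t=0$. Moreover $u_\varepsilon\to0$ as $|x|\to\infty$, uniformly in $\varepsilon$ and in $t\le T$.*

*Proof of Lemma 5.2.* Let $\gamma=\gamma_{1-\Lambda}$. We claim that, for $x_0\in\overline H$ and $M>0$,

$$u_\varepsilon^*(x_0,t)\le\sup_x\{u_0(x)-M\gamma(x-x_0)^4\}+C(M^{1/2}+M^{1/4})\,t,\tag{5.1}$$

where $C$ depends only on $n$, $\Lambda$, $f$ and $\sup|u_\varepsilon|$.

Otherwise, for some $T$ and small $\eta>0$, the function
$$u_\varepsilon^*-M\gamma(x-x_0)^4-C(M^{1/2}+M^{1/4})t-\eta/(T-t)$$
has a maximum at a positive time. There $M\gamma^4\le2\sup|u_\varepsilon|$, so the interior inequality fails if $C$ is large. If $x\ne x_0$, the boundary inequality fails by (2.2). If $x=x_0$, we contradict (F4). This proves (5.1).

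Letting $M\to0$ in (5.1) and in its analogue for $-u_\varepsilon$ gives the uniform bound. Large $M$ then gives the initial condition, and small $M$ gives the decay. ∎

**Lemma 5.3.** *The functions $\overline u$ and $\underline u$ are respectively a subsolution and a supersolution of (1.1), (1.4).*

*Proof of Lemma 5.3.* Replacing $(u,g,f)$ by $(-u,-g,-f)$ replaces $(d_-,d_+)$ by $(-d_+,-d_-)$. Theorem 3.1 covers both signs, so it suffices to treat $\overline u$. The equation in $H$ follows from the usual stability.

Let $\overline u-\phi$ have a strict local maximum at $(x_0,t_0)$, with $x_0\in W$ and $t_0>0$, and suppose that the interior inequality fails there. Along a subsequence, $u_\varepsilon^*-\phi$ has local maxima at points $(x_\varepsilon,t_\varepsilon)\to(x_0,t_0)$. These points lie on $W$ and satisfy
$$-\phi_{x_n}\le(\Lambda-2)|D'\phi|.$$
If $D'\phi(x_0,t_0)=0$, the last two entries in (1.4) are nonpositive, and we are done. Otherwise put $c_0=-\phi_{x_n}/|D'\phi|$ at $(x_0,t_0)$. We must show that $c_0\le d_+$, and that $c_0\le d_-$ if $\phi_t(x_0,t_0)>0$.

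*Step 1. The receding angle.* By (F1), the set
$$Z^\varepsilon=\{u_\varepsilon^*\ge u_\varepsilon^*(x_\varepsilon,t_\varepsilon)\}$$
is a $(g(\cdot/\varepsilon),|f|)$-subflow. In a fixed neighbourhood of $(x_0,t_0)$, the function $-\phi$ attains its maximum on $Z^\varepsilon$ at $(x_\varepsilon,t_\varepsilon)$. Corollary 3.4 gives $c_0\le d_+$.

*Step 2. The advancing angle.* Suppose that $\phi_t(x_0,t_0)>0$ and $c_0>d_-$. Choose a rational $c\in(d_-,c_0)$. Then $-c<R(-g)$, so Theorem 3.1 (ii) applies to $b=-g$ with slope $-c$. Write $\ell=L_k$ and $\kappa=\kappa_k$.

At $(x_\varepsilon,t_\varepsilon)$, let $e=-D'\phi/|D'\phi|$ and $v=\phi_t/|D'\phi|$. The number $v$ stays bounded and bounded away from $0$. In the variables $X=(x-x_\varepsilon)/\varepsilon$ and $s=(t-t_\varepsilon)/\varepsilon^2$, Taylor's formula gives

$$\lambda_{c,e}(X)\le v\varepsilon s+C\varepsilon\ell^2\qquad\text{on } Z^\varepsilon\cap\{|X|\le2\ell,\ -\ell/(v\varepsilon)\le s\le1\}.\tag{5.2}$$

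Here $C$ depends on $\phi$, and $\varepsilon\ell^2\to0$.

By (∗), a copy of $\mathcal P$ occurs whose direction is within $\kappa^2$ of $-e$ and whose prescribed half ball contains $X=0$. Its position $z$ satisfies $|z|\le\kappa^2\ell$. We obtain a set $A\ni0$ that is $(-g-\ell^{-4},-\ell^{-4})$-static in $B_\ell(z)$ and satisfies
$$\lambda_{c,e}(X)\ge\kappa|X-z|^2/\ell-3\kappa^2\ell\qquad\text{on }A.$$
Comparison with (5.2) shows that $Z^\varepsilon$ misses $A$ at time $s=-\ell/(v\varepsilon)$. It also misses $A\cap\partial B_\ell(z)$ at all later times up to $s=1$.

The rescaled forcing is $\varepsilon|f|\le\ell^{-4}/2$. By Lemma 2.1, $Z^\varepsilon$ misses $A$ at time $s=0$. But $X=0$ belongs to both sets at that time. This contradiction proves that $c_0\le d_-$. ∎

*Proof of Theorem 1.2.* The numbers $d_\pm$ were defined in §3, and Theorem 4.1 gives the stated inequalities. By Lemmas 5.2 and 5.3, Lemma 5.1 applies to $\overline u$ and $\underline u$. Hence $\overline u=\underline u$, and $u_\varepsilon$ converges locally uniformly to a solution of (1.1), (1.4). The decay in Lemma 5.2 makes the convergence uniform on $\overline H\times[0,T]$. Uniqueness of the limit follows from Lemma 5.1. The event of probability one is fixed by (∗), and depends on neither $f$ nor $u_0$. ∎

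**Remark 5.1.** The strict inequality $d_-<d_+$ is proved only for $n=3$, because Lemma 4.2 uses that points have zero capacity on a two-dimensional surface. The Poisson structure is used essentially in Lemma 3.2, since it is nearly preserved by maps close to the identity. Periodic media and geometrically rough walls are not covered.
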